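\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{claim*}{Claim}

\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Uniform convexity and Kazhdan groups acting on dendrites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniform convexity of a metric is used to construct finitely generated groups with property (T) which act on dendrites without finite orbits. This solves a problem of Duchesne and Monod 2018.

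More precisely, every countable set of homeomorphisms of a Wa\.zewski dendrite lies in a group of homeomorphisms with four generators which has a fixed point whenever it acts isometrically on a uniformly convex Banach space. The same holds for the uniformly convex metric spaces on which a given sequence of graphs expands.
\end{abstract}

\maketitle

This paper shows that Kazhdan's property (T) does not prevent a discrete group from acting on a dendrite in a non-trivial way. A dendrite is a locally connected compact metrizable space in which any two points are joined by a unique arc. An action on it by homeomorphisms is called elementary if it preserves a point or a pair of points. A group with property (T) has a fixed point whenever it acts isometrically on a real tree, see \cite{BHV08}. For actions by homeomorphisms, Duchesne and Monod \cite{DM18} proved that lattices in simple groups of higher rank act only elementarily on dendrites. They asked for a Kazhdan group with a non-elementary action.

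The groups with property (T) which were known to have such an action are uncountable Polish groups, for instance the full homeomorphism groups of certain dendrites \cite{DM19} and the group studied by Duchesne in \cite{Duc20}. In these examples property (T) refers to continuous representations. To our knowledge no discrete example was known. The corresponding questions for the circle and the interval are discussed in \cite{Nav18,LMBT20}. We show in Theorem \ref{thm:main} and Corollary \ref{cor:T} that finitely generated examples exist on every Wa\.zewski dendrite. They can be chosen dense in the homeomorphism group, and they have the fixed point property on all superreflexive Banach spaces, which is considerably stronger than property (T).

The geometric idea comes from Kell's work on uniformly convex metric spaces \cite{Kel14}. His proof of the Banach-Saks property, which extends one of Yokota, rests on the following observation. If a finite set is enlarged and its variance hardly grows, then its center hardly moves. Since the variance is bounded, it cannot grow by a definite amount at each step. We apply this to the radii of the sets $S^{i}y$, where $S$ is a set of isometries of a $p$-product of a uniformly convex space. The outcome is that $S$ has a fixed point as soon as long words move points only boundedly further than the generators do. For $CAT(0)$-spaces an estimate of this kind is due to Breuillard and Fujiwara \cite{BF21}, and versions for random walks appear in \cite{Gro03,NS11,IKN12}.

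It remains to find homeomorphisms for which long words are short in this sense. We store copies of these words inside a single homeomorphism and recover them by commutators. Storing a prescribed sequence in this way is an idea of Galvin \cite{Gal95}, used for homeomorphisms in \cite{CF06,LRM18}, and the commutator trick goes back to Anderson \cite{And58} and Mather \cite{Mat71}. Two further points are needed here. The storing homeomorphism has to contain words in itself. Moreover, the many elements needed to address the copies must not all count as generators. For the latter we spread them over the vertices of an expander, much as in the zigzag product \cite{RVW02,MN14}.

The first section contains the fixed point criterion. The second collects what is needed about dendrites and solves certain self-referential equations for homeomorphisms. In the third section the group is constructed, and in the last one its fixed point property is proved.

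\section*{Convexity and displacement}

Let $(X,d)$ be a complete metric space admitting midpoints and let $p\in(1,\infty)$. For $a,b\ge0$ put $\mathcal{M}^{p}(a,b)=(\frac12a^{p}+\frac12b^{p})^{1/p}$. The following notion is taken from \cite{Kel14}.

\begin{defn}[uniform $p$-convexity]
The space $X$ is uniformly $p$-convex if for each $\epsilon>0$ there is $\rho(\epsilon)\in(0,1)$ with the following property. If $d(x,y)>\epsilon\mathcal{M}^{p}(d(x,z),d(y,z))$ and $m$ is a midpoint of $x$ and $y$, then
\[
d(m,z)\le(1-\rho(\epsilon))\,\mathcal{M}^{p}(d(x,z),d(y,z)).
\]
\end{defn}

Choosing $\epsilon$ small shows that $d(m,z)\le\mathcal{M}^{p}(d(x,z),d(y,z))$ holds for all triples.

For a finite set $\Omega$ let $\avg_{\omega}$ denote the average over $\omega\in\Omega$. We give the set $X^{\Omega}$ of maps $\Omega\to X$ the complete metric
\[
d_{p}(f,g)=\Big(\avg_{\omega}d(f(\omega),g(\omega))^{p}\Big)^{1/p}.
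\]

\begin{lem}\label{lem:product}
Let $X$ be uniformly $p$-convex. For each $\epsilon\in(0,1]$ there is $\theta(\epsilon)\in(0,1)$, not depending on $\Omega$, with the following property. Let $f,g,h\in X^{\Omega}$, and let $m(\omega)$ be a midpoint of $f(\omega)$ and $g(\omega)$ for each $\omega$. If $d_{p}(f,h)\le R$, $d_{p}(g,h)\le R$ and $d_{p}(f,g)>\epsilon R$, then
\[
d_{p}(m,h)\le(1-\theta(\epsilon))R.
\]
\end{lem}

\begin{proof}
Put $M(\omega)=\mathcal{M}^{p}(d(f(\omega),h(\omega)),d(g(\omega),h(\omega)))$. Then $\avg M^{p}\le R^{p}$ and $d(f(\omega),g(\omega))\le2M(\omega)$. Let $E$ be the set of $\omega$ with $d(f(\omega),g(\omega))>\frac{\epsilon}{2}M(\omega)$. We have
\[
\epsilon^{p}R^{p}<d_{p}(f,g)^{p}\le\left(\tfrac{\epsilon}{2}\right)^{p}R^{p}+2^{p}\avg1_{E}M^{p},
\]
so that $\avg1_{E}M^{p}\ge\frac12(\frac{\epsilon}{2})^{p}R^{p}$. Now use uniform $p$-convexity on $E$ and $d(m(\omega),h(\omega))\le M(\omega)$ outside of $E$. This gives
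\[
d_{p}(m,h)^{p}\le\avg M^{p}-\rho\left(\tfrac{\epsilon}{2}\right)\avg1_{E}M^{p}\le\left(1-\tfrac12\left(\tfrac{\epsilon}{2}\right)^{p}\rho\left(\tfrac{\epsilon}{2}\right)\right)R^{p}.\qedhere
\]
\end{proof}

Let $S$ be a finite set of isometries of $X^{\Omega}$ which contains the identity and is closed under inverses. Write $S^{i}$ for the set of products of $i$ elements of $S$, and define the displacement by
\[
\delta(f)=\max_{s\in S}d_{p}(f,sf).
\]

\begin{prop}[Fixed point criterion]\label{prop:criterion}
Let $X$ be uniformly $p$-convex, $\lambda\ge1$ and $k>8\lambda/\theta(\frac{1}{4\lambda})$. Assume that
\[
d_{p}(f,wf)\le\lambda\delta(f)\qquad\text{for all }f\in X^{\Omega}\text{ and }w\in S^{k}.
\]
Then $S$ has a common fixed point in $X^{\Omega}$.
\end{prop}

\begin{proof}
Fix $f$ with $\delta=\delta(f)>0$. Put $\theta=\theta(\frac{1}{4\lambda})$ and $\eta=\theta\delta/8$. The radii
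\[
r_{i}=\inf_{g\in X^{\Omega}}\max_{w\in S^{i}}d_{p}(g,wf)
\]
satisfy $0=r_{0}\le r_{1}\le\dots\le r_{k}\le\lambda\delta<k\eta$. Hence $r_{i}-r_{i-1}<\eta$ for some $i$. Put $R=r_{i}+\eta\le2\lambda\delta$ and choose $g$ with $d_{p}(g,wf)\le R$ for all $w\in S^{i}$.

Suppose $d_{p}(g,sg)>\delta/2$ for some $s\in S$. For $w\in S^{i-1}$ both $w$ and $s^{-1}w$ belong to $S^{i}$, so $g$ and $sg$ are both within distance $R$ of $wf$. In particular $R>\delta/4$. As $d_{p}(g,sg)>R/(4\lambda)$, Lemma \ref{lem:product} applied to a coordinatewise midpoint of $g$ and $sg$ yields
\[
r_{i-1}\le(1-\theta)R<R-\theta\delta/4=r_{i}-\eta.
\]
This contradicts the choice of $i$.

Therefore $\delta(g)\le\frac12\delta(f)$ and $d_{p}(f,g)\le2\lambda\delta(f)$. Repeating this step gives a Cauchy sequence whose limit has displacement zero.
\end{proof}

\subsection*{Expanders}

Let $\mathcal{G}$ be a sequence of finite $\Delta$-regular graphs whose numbers of vertices tend to infinity. By K\H{o}nig's theorem the adjacency matrix of such a graph is a sum of $\Delta$ permutation matrices. So we can describe a graph by its vertex set $\Omega$ and permutations $\pi_{1},\dots,\pi_{\Delta}$ of $\Omega$.

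\begin{defn}[expansion]
We say that $\mathcal{G}$ expands on $X$ with exponent $p$ if there is $\gamma<\infty$ such that for every graph of $\mathcal{G}$ and every $f\in X^{\Omega}$
\begin{equation}\label{eq:poincare}
\avg_{\omega,\omega'}d(f(\omega),f(\omega'))^{p}\le\frac{\gamma}{\Delta}\sum_{i=1}^{\Delta}\avg_{\omega}d(f(\omega),f(\pi_{i}\omega))^{p}.
\end{equation}
\end{defn}

\begin{example}\label{ex:spaces}
(1) Any sequence of expanders in the usual sense expands with exponent $2$ on Hilbert spaces. It then also expands on every Cartan-Hadamard manifold. Indeed, if $z$ is the barycenter of $f$, then $v=\exp_{z}^{-1}\circ f$ has mean zero and $\exp_{z}^{-1}$ is $1$-Lipschitz. The left side of \eqref{eq:poincare} is at most $4\avg|v|^{2}=2\avg|v(\omega)-v(\omega')|^{2}$, and the inequality for $v$ applies. These spaces are $CAT(0)$, hence uniformly $2$-convex.

(2) A uniformly convex Banach space is uniformly $2$-convex. To see this, take $z=0$ and $\mathcal{M}^{2}(\|x_{n}\|,\|y_{n}\|)=1$. If $\|\frac12(x_{n}+y_{n})\|\to1$, then $\|x_{n}\|$ and $\|y_{n}\|$ tend to $1$, and thus $\|x_{n}-y_{n}\|\to0$.

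(3) There is a sequence of $3$-regular graphs which expands with exponent $2$ on every superreflexive Banach space, with $\gamma$ depending on the space. The first sequence of bounded degree with this property was found by Lafforgue \cite{Laf08}. The statement as given is \cite[Theorem 1.1]{MN14}.
\end{example}

\section*{Dendrites and their homeomorphisms}

The order of a point $x$ of a dendrite is the number of components of the complement of $x$. The point is an end point, a regular point or a branch point if its order is one, two or at least three. Given a non-empty subset of $\{3,4,\dots,\infty\}$, there is up to homeomorphism exactly one dendrite whose branch points have their orders in this set, and in which each of these orders occurs on every arc. These are the (generalized) Wa\.zewski dendrites, see \cite{DM19}. From now on $D$ is one of them, equipped with a compatible metric.

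A \emph{half} is one of the two components of $D\setminus\{m\}$, where $m$ is a regular point. A half $V$ is open and connected, and $\overline{V}=V\cup\{m\}$. The opposite half is $V^{*}=D\setminus\overline{V}$. Two halves are \emph{separated} if their closures are disjoint. A homeomorphism is \emph{supported in} $V$ if it is the identity outside of $V$.

We use three standard facts.
\begin{enumerate}
\item[(D1)] The diameters of a sequence of pairwise disjoint connected subsets of a dendrite tend to zero \cite[Chapter V]{Why42}.
\item[(D2)] Every non-empty open subset of $D$ contains the closure of a half. This holds because the end points are dense in $D$ and each of them has a neighborhood base consisting of halves.
\item[(D3)] The group $\Homeo(D)$ is transitive on ordered pairs of distinct regular points. This is a special case of \cite[Proposition 6.1]{DM19}.
\end{enumerate}
An ordered pair of separated halves is determined by its two boundary points, since each of the halves is the one which avoids the boundary point of the other. So by (D3) the group $\Homeo(D)$ is transitive on ordered pairs of separated halves. By (D2) it is then also transitive on halves.

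Let countably many homeomorphisms $g_{\alpha}$ be supported in pairwise disjoint halves $V_{\alpha}$. We write $\prod_{\alpha}g_{\alpha}$ for the bijection which equals $g_{\alpha}$ on $V_{\alpha}$ and is the identity elsewhere. By (D1) it is a uniform limit of finite products, hence a homeomorphism. Powers and conjugates of such a product are computed factor by factor.

\begin{lem}\label{lem:basic}
There are halves $U$ and $H$ with $\overline{U}\subset H$ and homeomorphisms $t,b,\sigma$ of $D$ such that
\begin{enumerate}
\item the halves $t^{j}H$, $j\in\Z$, are pairwise separated,
\item $b$ is supported in $H$ and the halves $b^{i}U$, $i\ge0$, are pairwise disjoint,
\item $\sigma^{2}=1$ and $\sigma U^{*}=U$.
\end{enumerate}
The group generated by $t$ and $\sigma$ has no finite orbit.
\end{lem}

\begin{proof}
Take halves with $\overline{V_{1}}\subset V_{0}$ and a homeomorphism $t$ with $tV_{0}=V_{1}$. The open set $V_{0}\setminus\overline{V_{1}}$ is non-empty because $D$ is connected, and its images under the powers of $t$ are pairwise disjoint. Let $H$ be a half whose closure lies in it.

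Next take halves with $\overline{W_{1}}\subset W_{0}$ and $\overline{W_{0}}\subset H$. Both are separated from $H^{*}$, so there is a homeomorphism which preserves $H^{*}$ and maps $W_{0}$ onto $W_{1}$. Let $b$ agree with it on $H$ and be the identity elsewhere. Let $U$ be a half whose closure lies in $W_{0}\setminus\overline{W_{1}}$. Finally, choose $g$ with $gU=U^{*}$, and let $\sigma$ be $g$ on $\overline{U}$ and $g^{-1}$ on $U^{*}$.

Every point of $H$ has an infinite orbit under $t$, and $\sigma$ maps every point outside of $H$ into $H$. Hence there is no finite orbit.
\end{proof}

We fix these objects and put
\[
H_{j}=t^{j}H,\qquad U_{j}=t^{j}U,\qquad b_{j}=t^{j}bt^{-j}.
\]

\begin{lem}[Fragmentation]\label{lem:frag}
Let $N\ge1$. Every homeomorphism $q$ of $D$ is a product of two homeomorphisms, each of which is supported in $U_{l}^{*}$ for some $l\in\{0,N,2N,3N\}$.
\end{lem}

\begin{proof}
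A connected set which meets both $\overline{U_{2N}}$ and $\overline{U_{3N}}$ contains the boundary point of $U_{2N}$. This cannot happen for both of the disjoint sets $q\overline{U_{0}}$ and $q\overline{U_{N}}$. So there are $j\in\{0,N\}$ and $l\in\{2N,3N\}$ such that $qU_{j}$ is separated from $U_{l}$.

Choose a homeomorphism $g$ with $gU_{l}=U_{l}$ and $gU_{j}=qU_{j}$. Let $f$ be the identity on $U_{l}$, equal to $q$ on $U_{j}$ and equal to $g$ elsewhere. The definitions match at the two boundary points, so $f$ is a homeomorphism. It is supported in $U_{l}^{*}$, and $f^{-1}q$ is supported in $U_{j}^{*}$.
\end{proof}

The next lemma produces homeomorphisms which contain copies of themselves.

\begin{lem}[Self-referential equations]\label{lem:self}
Let $J\subset\Z$ be the disjoint union of $J^{0}$ and $J^{1}$. For $j\in J^{0}$ let a homeomorphism $y_{j}$ supported in $H_{j}$ be given. For $j\in J^{1}$ let $I_{j}$ be a countable set, and for $\alpha\in I_{j}$ let $\varphi_{\alpha}\in\Homeo(D)$, $j(\alpha)\in J$ and $e(\alpha)\in\Z$. Assume that for each $j\in J^{1}$ the halves $\varphi_{\alpha}H_{j(\alpha)}$, $\alpha\in I_{j}$, are pairwise disjoint subsets of $H_{j}$.

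Then there are homeomorphisms $y_{j}$ supported in $H_{j}$, $j\in J^{1}$, such that
\[
y_{j}=\prod_{\alpha\in I_{j}}\varphi_{\alpha}\,y_{j(\alpha)}^{e(\alpha)}\,\varphi_{\alpha}^{-1}\qquad\text{for all }j\in J^{1}.
\]
\end{lem}

\begin{proof}
A chain from $j\in J^{1}$ is a finite sequence $\mathbf{a}=(\alpha_{1},\dots,\alpha_{s})$ such that $\alpha_{1}\in I_{j}$, $j(\alpha_{i})\in J^{1}$ and $\alpha_{i+1}\in I_{j(\alpha_{i})}$ for $i<s$, and $j(\alpha_{s})\in J^{0}$. Put
\[
\varphi_{\mathbf{a}}=\varphi_{\alpha_{1}}\cdots\varphi_{\alpha_{s}},\qquad e(\mathbf{a})=e(\alpha_{1})\cdots e(\alpha_{s}),\qquad j(\mathbf{a})=j(\alpha_{s}).
\]
No chain from $j$ is a proper initial segment of another one. Looking at the first place where two chains differ, we see that the halves $\varphi_{\mathbf{a}}H_{j(\mathbf{a})}$ are pairwise disjoint subsets of $H_{j}$. So we may define
\[
y_{j}=\prod_{\mathbf{a}}\varphi_{\mathbf{a}}\,y_{j(\mathbf{a})}^{e(\mathbf{a})}\,\varphi_{\mathbf{a}}^{-1},
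\]
where the product runs over all chains from $j$. The factors with first entry $\alpha_{1}=\alpha$ multiply to $\varphi_{\alpha}y_{j(\alpha)}^{e(\alpha)}\varphi_{\alpha}^{-1}$, which proves the equation.
\end{proof}

\section*{Construction of the group}

Fix a sequence $\mathcal{G}$ of $\Delta$-regular graphs as above and a sequence $(g_{k})_{k\ge1}$ in $\Homeo(D)$. We will add a fourth homeomorphism $\tau$ to $t,b,\sigma$. For each $k$ it will store a finite set of words of length at most $k$.

\subsection*{Words}

Consider a graph of $\mathcal{G}$ with vertex set $\Omega=\{0,\dots,n-1\}$, and let $N,k\ge1$. For the moment $\tau$ and $B$ are just symbols. Let $S$ be the list consisting of the identity, the permutations $\pi_{1},\dots,\pi_{\Delta}$, the six functions on $\Omega$ given by
\begin{equation}\label{eq:generators}
\omega\mapsto\sigma,\quad\omega\mapsto\tau,\quad\omega\mapsto B,\quad\omega\mapsto t^{N\omega},\quad\omega\mapsto t^{Nn\omega},\quad\omega\mapsto t^{Nn^{2}\omega},
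\end{equation}
and the inverses of these permutations and functions. It has $2\Delta+13$ entries.

If $t,\sigma,\tau,B$ act by isometries on a space $X$, then $S$ acts by isometries on $X^{\Omega}$. A permutation acts by $(\pi f)(\omega)=f(\pi^{-1}\omega)$, and a function $g$ by $(gf)(\omega)=g(\omega)f(\omega)$. For a sequence $w$ of $k$ entries of $S$ and for $\omega\in\Omega$, these rules give a formula
\begin{equation}\label{eq:word}
(wf)(\omega)=u_{w,\omega}\,f(\omega').
\end{equation}
Here $\omega'\in\Omega$ and the formal word $u_{w,\omega}$ depend only on $w$ and $\omega$. The word has at most $k$ letters. Each letter is $\sigma$, $\tau^{\pm1}$, $B^{\pm1}$ or $t^{a}$ with $a\in N\Z$ and $|a|<Nn^{3}$.

Let $\mathcal{W}$ be the set of all words $u_{w,\omega}$. Let $A$ be the set of all sums $\sum_{i}\epsilon_{i}a_{i}$, where $\epsilon_{i}\in\{-1,0,1\}$ and $t^{a_{1}},t^{a_{2}},\dots$ are the letters of the form $t^{a}$ in one word of $\mathcal{W}$. Then $0\in A=-A$ and
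\begin{equation}\label{eq:count}
|\mathcal{W}|\le(2\Delta+13)^{k}n,\qquad|A|\le3^{k}|\mathcal{W}|,\qquad A\subset N\Z\cap(-kNn^{3},kNn^{3}).
\end{equation}
The point of these bounds is that, for fixed $k$, the first two are linear in $n$.

\subsection*{Places for the words}

We now choose a graph and a number $N$ for each $k$, and mark the resulting objects by the index $k$. Put $N_{1}=1$ and suppose that $N_{k}$ is given. For a graph with $n_{k}\ge2$ vertices let
\[
E_{k}=\{0,N_{k},2N_{k},\dots,(n_{k}^{3}-1)N_{k}\}.
\]
By \eqref{eq:count} we can choose the graph so large that $n_{k}^{3}>(3|\mathcal{W}_{k}|+6)|A_{k}|$. Picking elements one after the other, we then find a set $J_{k}\subset E_{k}\setminus\{0\}$ with $3|\mathcal{W}_{k}|+6$ elements such that no two distinct elements of $J_{k}\cup\{0\}$ differ by an element of $A_{k}$. Put
\[
N_{k+1}=(k+1)N_{k}n_{k}^{3}
\]
and continue. Let $J$ be the union of the disjoint sets $J_{k}$.

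\begin{lem}\label{lem:sep}
For every $k$, no two distinct elements of $J\cup\{0\}$ differ by an element of $A_{k}$.
\end{lem}

\begin{proof}
Let $j<j'$ be two such elements and let $j'\in J_{s}$.

Suppose $s>k$. If $j\in J_{s}$, then $j'-j\ge N_{s}$. Otherwise $j<N_{s-1}n_{s-1}^{3}$, and so $j'-j>(s-1)N_{s-1}n_{s-1}^{3}$. In both cases $j'-j\ge kN_{k}n_{k}^{3}$, which excludes $j'-j\in A_{k}$.

If $s<k$, then $0<j'-j<N_{k}$. If $s=k$ and $j\notin J_{k}\cup\{0\}$, then $0<j<N_{k}$. In these two cases $j'-j$ is not a multiple of $N_{k}$. The remaining case holds by the choice of $J_{k}$.
\end{proof}

Single out two elements $\beta_{k}$ and $\nu_{k}$ of $J_{k}$. The other elements of $J_{k}$ are called \emph{slots}. We assign three of them to each word of $\mathcal{W}_{k}$, two to $t$ and two to $g_{k}$.

Call a family $(y_{j})_{j\in J}$ of homeomorphisms \emph{admissible} if $y_{j}$ is supported in $H_{j}$ for all $j$, and $y_{\beta_{k}}=b_{\beta_{k}}$ and $y_{\nu_{k}}=1$ for all $k$. Given such a family, we turn each word of $\mathcal{W}_{k}$ into a homeomorphism by substituting
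\begin{equation}\label{eq:subst}
\tau=\prod_{j\text{ a slot}}y_{j},\qquad B=b_{\beta_{k}}.
\end{equation}
The product runs over the slots in all of $J$, so that $\tau$ does not depend on $k$.

\begin{lem}[Normal form]\label{lem:normal}
Let $u\in\mathcal{W}_{k}$. There are a homeomorphism $q_{u}$, a finite set $P_{u}$ of homeomorphisms containing the identity, and integers $e_{u}(\varphi,j)$ with the following properties.
\begin{enumerate}
\item The halves $\varphi H_{j}$, $(\varphi,j)\in P_{u}\times J$, are pairwise disjoint.
\item For every admissible family, $u=h_{u}q_{u}$ with
\[
h_{u}=\prod_{\varphi\in P_{u}}\ \prod_{j\in J\setminus\{\nu_{k}\}}\varphi\,y_{j}^{e_{u}(\varphi,j)}\,\varphi^{-1}.
\]
\end{enumerate}
In particular, the halves occurring in $h_{u}$ are contained in $U_{\nu_{k}}^{*}$.
\end{lem}

\begin{proof}
Delete the letters $\tau^{\pm1}$ and $B^{\pm1}$ from $u$. Let $q_{u}$ be the homeomorphism represented by the remaining word. Let $P_{u}$ be the set of homeomorphisms represented by its initial segments, including the empty one.

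For (1) it is enough to show the following. If $\varphi\ne\varphi'$ are in $P_{u}$ and $j\in J$, then $\varphi^{-1}\varphi'H_{j}\subset H_{l}$ for some $l\notin J$. The element $\varphi^{-1}\varphi'$ is represented by a segment of the remaining word or by the inverse of such a segment. Merging powers of $t$ and cancelling $\sigma^{2}$ gives
\[
\varphi^{-1}\varphi'=t^{a_{0}}\sigma t^{a_{1}}\sigma\cdots\sigma t^{a_{s}},\qquad a_{i}\in A_{k},\quad a_{i}\ne0\text{ for }0<i<s.
\]

If $s=0$, then $a_{0}\ne0$. The image of $H_{j}$ is $H_{j+a_{0}}$, and $j+a_{0}\notin J$ by Lemma \ref{lem:sep}.

Let $s\ge1$. For $l\ne0$ we have $H_{l}\subset U^{*}$ and hence $\sigma H_{l}\subset H_{0}$. By Lemma \ref{lem:sep} we know $j+a_{s}\ne0$. So the last two factors map $H_{j}$ into $H_{0}$, and each factor $\sigma t^{a_{i}}$ with $0<i<s$ maps $H_{0}$ into itself. The image of $H_{j}$ thus lies in $H_{a_{0}}$, and $a_{0}\notin J$ by Lemma \ref{lem:sep}.

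For (2), move the letters $\sigma$ and $t^{a}$ to the right end of $u$. This writes $uq_{u}^{-1}$ as a finite product of conjugates $\varphi\tau^{\pm1}\varphi^{-1}$ and $\varphi B^{\pm1}\varphi^{-1}$ with $\varphi\in P_{u}$. Insert \eqref{eq:subst}. By (1), factors $\varphi y_{j}\varphi^{-1}$ belonging to different pairs $(\varphi,j)$ have disjoint supports. Collecting them gives the formula, with exponents which depend only on the formal word $u$.

The last statement follows from (1), since $1\in P_{u}$ and $\overline{U_{\nu_{k}}}\subset H_{\nu_{k}}$.
\end{proof}

\subsection*{Storing the words}

We use the convention $[x,y]=xyx^{-1}y^{-1}$.

\begin{prop}\label{prop:store}
There is an admissible family for which the following holds for all $k$. Each of the homeomorphisms $t$, $g_{k}$ and $u\in\mathcal{W}_{k}$ is a product of at most three elements of the form
\begin{equation}\label{eq:short}
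c^{-1}[\tau,b_{j}]\,c,\qquad c=t^{j}\sigma t^{-l},\qquad j,l\in E_{k}.
\end{equation}
\end{prop}

\begin{proof}
To every slot $j\in J_{k}$ we attach a number $l_{j}\in E_{k}$ and a homeomorphism $f_{j}$ supported in $U_{l_{j}}^{*}$.

The two slots of $t$ receive the two factors of $t$ given by Lemma \ref{lem:frag} with $N=N_{k}$. The same is done for $g_{k}$. Two of the three slots of a word $u$ receive the two factors of $q_{u}$. None of these homeomorphisms depends on the admissible family. The third slot of $u$ receives $f_{j}=h_{u}$ and $l_{j}=\nu_{k}$. This one does depend on the family.

The homeomorphism $c_{j}=t^{j}\sigma t^{-l_{j}}$ maps $U_{l_{j}}^{*}$ onto $U_{j}$, and the halves $b_{j}^{i}U_{j}$, $i\ge0$, are pairwise disjoint subsets of $H_{j}$.

\begin{claim*}
There is an admissible family such that for every slot $j$
\begin{equation}\label{eq:slot}
y_{j}=\prod_{i\ge0}b_{j}^{i}\,c_{j}f_{j}c_{j}^{-1}\,b_{j}^{-i}.
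\end{equation}
\end{claim*}

\begin{proof}[Proof of claim]
Let $J^{1}$ be the set of third slots of words and let $J^{0}=J\setminus J^{1}$. For $j\in J^{0}$ the homeomorphism $y_{j}$ is prescribed, either by admissibility or by \eqref{eq:slot}.

Let $j$ be the third slot of $u\in\mathcal{W}_{k}$. By Lemma \ref{lem:normal}, equation \eqref{eq:slot} reads
\[
y_{j}=\prod_{(i,\varphi,j')}(b_{j}^{i}c_{j}\varphi)\,y_{j'}^{e_{u}(\varphi,j')}\,(b_{j}^{i}c_{j}\varphi)^{-1},
\]
where $i\ge0$, $\varphi\in P_{u}$ and $j'\in J\setminus\{\nu_{k}\}$. The halves $\varphi H_{j'}$ are pairwise disjoint subsets of $U_{\nu_{k}}^{*}$. Hence the halves $b_{j}^{i}c_{j}\varphi H_{j'}$ are pairwise disjoint subsets of $H_{j}$. All data in these equations are independent of the unknown family, so Lemma \ref{lem:self} provides a solution.
\end{proof}

Take this family and let $j$ be a slot. The homeomorphism $y_{j}^{-1}\tau$ is the identity on $H_{j}$, so it commutes with $b_{j}$. Furthermore, $b_{j}y_{j}b_{j}^{-1}$ is the product in \eqref{eq:slot} with the factor $i=0$ removed. Therefore
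\[
[\tau,b_{j}]=y_{j}\,(b_{j}y_{j}b_{j}^{-1})^{-1}=c_{j}f_{j}c_{j}^{-1}.
\]
Thus every $f_{j}$ has the form \eqref{eq:short}. Each of $t$, $g_{k}$ and $u=h_{u}q_{u}$ is the product of the homeomorphisms attached to its slots.
\end{proof}

With this choice of $\tau$ we define
\[
\Gamma=\langle t,b,\sigma,\tau\rangle\subset\Homeo(D).
\]

\section*{Fixed points}

\begin{thm}\label{thm:main}
Let $D$ be a Wa\.zewski dendrite and let $\mathcal{G}$ be a sequence of finite regular graphs of fixed degree whose sizes tend to infinity. Every countable subset of $\Homeo(D)$ is contained in a subgroup $\Gamma$ with four generators which has the following properties.
\begin{enumerate}
\item $\Gamma$ has no finite orbit in $D$.
\item Let $p\in(1,\infty)$ and let $X$ be a non-empty complete uniformly $p$-convex metric space on which $\mathcal{G}$ expands with exponent $p$. Then every isometric action of $\Gamma$ on $X$ has a fixed point.
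\end{enumerate}
\end{thm}

\begin{cor}\label{cor:T}
For every Wa\.zewski dendrite $D$ there is a dense subgroup $\Gamma\subset\Homeo(D)$ with four generators which, as a discrete group, has property (T). All orbits of $\Gamma$ in $D$ are dense, and in particular the action is non-elementary.

Moreover, $\Gamma$ can be chosen so that it has a fixed point for every affine action with uniformly bounded linear part on a superreflexive Banach space, and for every isometric action on a Cartan-Hadamard manifold.
\end{cor}

\begin{proof}[Proof of the Theorem]
Let $(g_{k})$ run through the given set and let $\Gamma$ be the group constructed above. It contains all $g_{k}$ by Proposition \ref{prop:store}, and (1) follows from Lemma \ref{lem:basic}.

Let $\Gamma$ act isometrically on $X$, and let $\gamma$ be the constant in \eqref{eq:poincare}. Put
\[
\lambda=601\,(1+2\gamma^{1/p})
\]
and fix $k>8\lambda/\theta(\frac{1}{4\lambda})$. This is possible because neither $\gamma$ nor $\theta$ depends on the graph. Write $\Omega,n,N,S$ for the objects chosen for this $k$, and let $S$ act on $X^{\Omega}$ with $B=b_{\beta_{k}}$. We check the assumption of Proposition \ref{prop:criterion}. Let $f\in X^{\Omega}$ and $\delta=\delta(f)$.

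Step 1: we replace $f$ by a constant map. The right side of \eqref{eq:poincare} is at most $\gamma\delta^{p}$. Hence $f$ has a value $x$ such that, viewing $x$ as a constant map,
\[
d_{p}(f,x)\le\gamma^{1/p}\delta.
\]
It follows that $d_{p}(x,sx)\le\delta_{1}$ for all $s\in S$, where $\delta_{1}=(1+2\gamma^{1/p})\delta$. For $g\in\Gamma$ put $|g|=d(x,gx)$, so that $|gg'|\le|g|+|g'|$ and $|g^{-1}|=|g|$. The six functions in \eqref{eq:generators} give
\begin{equation}\label{eq:cheap}
|\sigma|,\ |\tau|,\ |b_{\beta_{k}}|\le\delta_{1},\qquad\avg_{\omega}|t^{M\omega}|\le\delta_{1}\quad\text{for }M\in\{N,Nn,Nn^{2}\}.
\end{equation}

Step 2: we show that $|t^{j}|\le24\delta_{1}$ for all $j\in E_{k}$. Let $M$ be as in \eqref{eq:cheap} and let $0\le a\le n/2$ be an integer. Summing
\[
|t^{Ma}|\le|t^{M\omega}|+|t^{M(\omega+a)}|
\]
over $\omega=0,\dots,n-a-1$ gives $(n-a)|t^{Ma}|\le2n\delta_{1}$, and hence $|t^{Ma}|\le4\delta_{1}$. Every $a\in\{0,\dots,n-1\}$ is a sum of two such numbers, so $|t^{Ma}|\le8\delta_{1}$ for these. Expanding $j/N$ in base $n$ proves the bound.

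Step 3: we estimate the stored words. Let $j,l\in E_{k}$. Since $|j-\beta_{k}|\in E_{k}$ and $b_{j}=t^{j-\beta_{k}}b_{\beta_{k}}t^{\beta_{k}-j}$, we get
\[
|b_{j}|\le49\delta_{1},\qquad|t^{j}\sigma t^{-l}|\le49\delta_{1}.
\]
So an element of the form \eqref{eq:short} moves $x$ by at most $198\delta_{1}$. By Proposition \ref{prop:store}
\begin{equation}\label{eq:final}
|t|\le600\delta_{1},\qquad|u|\le600\delta_{1}\quad\text{for all }u\in\mathcal{W}_{k}.
\end{equation}
For $w\in S^{k}$, formula \eqref{eq:word} gives $(wx)(\omega)=u_{w,\omega}x$, and thus $d_{p}(x,wx)\le600\delta_{1}$. Consequently
\[
d_{p}(f,wf)\le2d_{p}(f,x)+d_{p}(x,wx)\le601\delta_{1}=\lambda\delta(f).
\]

Proposition \ref{prop:criterion} now yields an $f$ with $\delta(f)=0$. For this $f$ we have $\delta_{1}=0$. By \eqref{eq:cheap} and \eqref{eq:final} the corresponding point $x$ is fixed by $\sigma$, $\tau$, $b_{\beta_{k}}$ and $t$. These elements generate $\Gamma$.
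\end{proof}

\begin{proof}[Proof of the Corollary]
The group $\Homeo(D)$ is separable in the topology of uniform convergence. Apply the theorem to a countable dense subset and to the graphs of Example \ref{ex:spaces}(3).

Every point of $D$ lies in a half, every non-empty open set contains a half, and $\Homeo(D)$ is transitive on halves. So all orbits of $\Homeo(D)$ are dense, and the same is true for its dense subgroup $\Gamma$.

By Example \ref{ex:spaces}, $\Gamma$ has a fixed point for all isometric actions on uniformly convex Banach spaces and on Cartan-Hadamard manifolds. A uniformly bounded representation on a superreflexive space preserves an equivalent uniformly convex norm \cite[Proposition 2.3]{BFGM07}, so this case is included. Finally, for countable groups the fixed point property on real Hilbert spaces is equivalent to property (T) by the theorem of Delorme and Guichardet \cite[Theorem 2.12.4]{BHV08}.
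\end{proof}

\begin{rem*}
(1) For property (T) alone any sequence of ordinary expanders can be used. The theorem of Lafforgue and Mendel-Naor is needed only for the statement about Banach spaces.

(2) We do not claim that $\Gamma$ is finitely presented. By a theorem of Shalom it is a quotient of a finitely presented group with property (T), see \cite[Section 3.4]{BHV08}. That group also acts on $D$ with dense orbits, though perhaps not faithfully.

(3) No curvature assumption on $X$ enters the proof beyond uniform convexity. The expansion hypothesis is essential to the argument, however. In particular, the theorem makes no statement about arbitrary $CAT(0)$-spaces.
\end{rem*}

\end{document}
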